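\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coupling}[theorem]{Coupling}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\UC}{\mathtt{UC}}
\newcommand{\Good}{\mathtt{Good}}
\newcommand{\Sh}{\mathtt{Sh}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ps}{p_{\mathrm{slab}}}

\title[Exponential Mixing at Almost Every Temperature]{The Supercritical Potts and Random-Cluster Models: Exponential Mixing at Almost Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

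\begin{document}

\begin{abstract}
Truncated correlations of the Ising model decay exponentially throughout the ordered phase, but the known proofs use random currents and do not reach the Potts model. We prove that, for every $d\geq 3$ and every real $q\geq 1$, the random-cluster model on $\Z^d$ is exponentially ratio weak mixing at all $p$ above the slab threshold, apart from a closed set of Lebesgue measure zero. Off this set, the Potts model has exponentially decaying truncated correlations, its free energy and magnetisation are analytic, and the $q$-flow model mixes exponentially. The same argument shows that every attractive finite-range lattice gas mixes exponentially for an open set of external fields of full measure.
\end{abstract}

\maketitle

\section{Introduction}
The pure phases of the Potts model are expected to have a finite correlation length at every non-critical temperature. For the random-cluster model $\phi$ with cluster weight $q\geq1$, the corresponding prediction is that boundary conditions are forgotten exponentially fast whenever $p\neq p_c$. For $p<p_c$, this follows from the sharpness theorem of Duminil-Copin, Raoufi and Tassion \cite{DRT}, and duality then settles $d=2$. For $d\geq 3$ and $p>p_c$, the Ising case $q=2$ is a theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR}, recently given a new proof by Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS}. Both proofs rest on the switching lemma for random currents.

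Hansen and Klausen \cite{HK} transferred the result of \cite{DGR} to the loop O(1) and random current models. Their results for $q>2$ are weaker for want of the corresponding input, and they single out exponential decay of truncated Potts correlations above the slab threshold as a goal \cite[Section 1.2]{HK}. Above this threshold $\ps$, the geometry of clusters is described by Pisztora's coarse graining \cite{Pis}, but mixing is not expected to follow directly from it \cite[Remark 1.3]{DG}. To our knowledge, for $q\notin\{1,2\}$ and $d\geq3$, supercritical exponential mixing has only been available perturbatively, for $p$ near $1$ or $q$ large \cite{LMMRS}. Convexity shows that the free and wired measures $\phi^0_p$ and $\phi^1_p$ agree off a countable set of $p$ \cite{Gri}, but gives no exponential rate and allows that set to be dense. In this paper, we prove exponential mixing for all $q\geq 1$ and all $p>\ps$ outside a closed null set.

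Let $\Lambda_n=[-n,n]^d\cap\Z^d$, and let $\mathcal A_{\Lambda_n}$ consist of the events determined inside $\Lambda_n$. We say that the model is \emph{exponentially ratio weak mixing} at $p$ if $\phi^0_p=\phi_p^1=:\phi_p$ and there are $c,C>0$ such that, for all $n$ and all boundary conditions $\xi$,
\begin{equation}\label{RWM}
\forall A\in\mathcal A_{\Lambda_n}:\qquad \big|\phi^\xi_{\Lambda_{2n},p}[A]-\phi_p[A]\big|\leq Ce^{-cn}\phi_p[A].\tag{RWM}
\end{equation}
This implies $|\phi_p[A\cap B]-\phi_p[A]\phi_p[B]|\leq Ce^{-cn}\phi_p[A]\phi_p[B]$ for every event $B$ determined outside $\Lambda_{2n}$. Fix an edge $e_0$ at the origin and set
$$
\chi(p)=\sum_{f\in E(\Z^d)}\Cov_{\phi^1_p}(\omega_{e_0},\omega_f),
$$
which plays the role of the specific heat.

\begin{theorem}\label{thm:main}
For any $d\geq3$ and $q\geq1$, there is an open set $\mathcal U\subseteq(\ps,1)$ such that \eqref{RWM} holds for every $p\in\mathcal U$, and $\mathcal N=(\ps,1)\setminus\mathcal U$ has Lebesgue measure zero. Furthermore, $\chi(p)=\infty$ for all but countably many $p\in\mathcal N$.
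\end{theorem}

In particular, the points of phase coexistence above $\ps$ are nowhere dense. The last sentence of the theorem says that, up to countably many exceptions, summable correlations decay exponentially. For the high-temperature Ising model, an implication of this kind comes from Simon's inequality \cite{Sim}. No such inequality is used here.

For integer $q$, let $\pi_\beta$ be the state of the Potts model, with weights $\exp(\beta\sum_{v\sim w}\id_{\sigma_v=\sigma_w})$, obtained from the constant boundary condition $1$.

\begin{theorem}\label{thm:Potts}
Let $d\geq3$, $q\in\N_{\geq2}$ and $1-e^{-\beta}\in\mathcal U$. There are $c,C>0$ such that
$$
|\pi_\beta[A\cap B]-\pi_\beta[A]\pi_\beta[B]|\leq Ce^{-cn}
$$
whenever $A$ depends on the spins in $\Lambda_n$ and $B$ on the spins outside $\Lambda_{8n}$. In particular, the truncated two-point functions decay exponentially. Moreover, the free energy and the spontaneous magnetisation are analytic at $\beta$.
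\end{theorem}

The mechanism behind these results is monotonicity. Let $(\Phi_W)_{W\subset\Z^d}$ be a real-valued, translation invariant, finite-range interaction on $\{0,1\}^{\Z^d}$, and consider the lattice gas with formal weight $\exp(h\sum_v\omega_v+\sum_W\Phi_W(\omega))$. It is \emph{attractive} if the conditional probability that a site is occupied is an increasing function of the other sites. This is the FKG lattice condition, and it does not depend on $h$.

\begin{theorem}\label{thm:gas}
For any attractive lattice gas on $\Z^d$ as above, there is a closed set of Lebesgue measure zero such that, for all $h\in\mathbb R$ outside it, the Gibbs measure is unique and exponentially ratio weak mixing.
\end{theorem}

\subsection{Organisation of Paper}
Section \ref{sec:setup} collects the inputs from the literature. In Section \ref{sec:proofs}, we state our main technical result, Theorem \ref{thm:criterion}, deduce Theorems \ref{thm:main} and \ref{thm:Potts} from it, and then prove it. Section \ref{sec:gas} treats lattice gases, and Section \ref{sec:flow} treats $q$-flows and gauge theories.

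The proof concerns algorithms which query $N$ edges and try to find a region of unusual edge density. Choose $p_-<p<p_+$, close together, such that the sums defining $\chi(p_\pm)$ have small tails. There are three steps.
\begin{enumerate}
\item At $p_\pm$, the excess of open edges which an algorithm finds is, \emph{on average}, a small fraction of $N$. This comes from the OSSS inequality \cite{OSSS}, in the form for monotonic measures due to \cite{DRT} and stated for two functions by Hutchcroft \cite{Hut}.
\item An excess which can be found at $p$ with probability $e^{-o(N)}$ can be found at $p_+$ with probability close to one, by another algorithm with the same number of queries. The same goes for deficits and $p_-$. Thus the bound on averages at $p_\pm$ becomes a \emph{large deviation} bound at $p$.
\item If flipping one edge causes a long chain of disagreements, then following the chain is an algorithm which finds an excess or a deficit of order $N$. Hence long chains are exponentially unlikely.
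\end{enumerate}
The second step uses a supermartingale which is an adaptive version of the transport proof of the four functions theorem by Gozlan, Roberto, Samson and Tetali \cite{GRST}; see also \cite{HKS}. Trading a conditioning for a change of parameter is in the spirit of Grimmett and Piza \cite{GP} and of Vanneuville \cite{Van}. The exploration in the third step is a block version, as in \cite{DGR}, of the disagreement coupling of van den Berg and Maes \cite{BM}.

\subsection{Open Problems}
Theorem \ref{thm:main} stops short of the full prediction in two ways. First, we do not address the equality $\ps=p_c$, conjectured in \cite{Pis} and proved for $q=1$ in \cite{GM} and for $q=2$ in \cite{Bod}. Second, we do not show that the exceptional set is empty.

\begin{question}
Is $\mathcal N=\emptyset$ for all $d\geq3$ and $q\geq1$?
\end{question}
Our proof gives $p\in\mathcal U$ as soon as the edge density is continuous at $p>\ps$ and the series defining $\chi$ converges uniformly near $p$. Monotonicity alone cannot supply this: the low-temperature Ising model shows that the exceptional set in Theorem \ref{thm:gas} need not be empty.

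\begin{question}
Can the exceptional set in Theorem \ref{thm:gas} always be taken countable?
\end{question}

\section{Setup, notation, and standard inputs}\label{sec:setup}
Fix $d\geq3$ and $q\geq1$. Let $E_n$ be the set of edges with both endpoints in $\Lambda_n$. A configuration is identified with its set of open edges, and $\vee,\wedge$ denote union and intersection. We write $\mu[\,\cdot\,]$ for both probabilities and expectations, and $\mu[\omega_F]$ for the probability of agreeing with $\omega$ on the edge set $F$. Distances are taken in the supremum norm, and the distance between two edges is that between their midpoints.

For a finite edge set $E$, let $\partial E$ be the set of vertices incident both to $E$ and to its complement. A boundary condition $\xi$ is a partition of $\partial E$, and $\kappa^\xi(\omega)$ is the number of clusters of $\omega\in\{0,1\}^E$ after each class of $\xi$ is identified to a point. The free and wired conditions are denoted by $0$ and $1$. The random-cluster measure is
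$$
\phi^\xi_{E,p}[\omega]\propto e^{h(p)|\omega|}q^{\kappa^\xi(\omega)},\qquad h(p)=\log\frac p{1-p},
$$
and $\phi^\xi_{\Lambda_n,p}=\phi^\xi_{E_n,p}$. Let $\MM_p(E)$ be the set of convex combinations of the measures $\phi^\xi_{E,p}$.

The following facts can be found in \cite[Chapters 2--4]{Gri}. The function $\kappa^\xi$ is supermodular, and for $\omega\subseteq\omega'$,
\begin{equation}\label{eq:kappa}
\kappa^0(\omega')-\kappa^0(\omega)\leq\kappa^\xi(\omega')-\kappa^\xi(\omega)\leq\kappa^1(\omega')-\kappa^1(\omega).
\end{equation}
The spatial Markov property (SMP) states that, for $\mu\in\MM_p(E)$ and $F\subseteq E$, the law of $\omega|_F$ given any event determined outside $F$ lies in $\MM_p(F)$. The comparison between boundary conditions (CBC) states that $\phi^\xi_{E,p}$ increases stochastically as $\xi$ gets coarser.

A strictly positive measure $\mu$ is \emph{monotonic} if $\mu[\omega_e\mid\omega_F]$ is increasing in $\omega_F$ for all $e$ and $F$. Such a measure satisfies the FKG inequality, and $\mu[\,\cdot\mid\omega_F]$ increases stochastically with $\omega_F$. Each $\phi^\xi_{E,p}$ is monotonic. The infinite volume measures $\phi_p^0,\phi^1_p$ are invariant under lattice automorphisms, and their marginals on $E$ are monotonic elements of $\MM_p(E)$.

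Let $V_L$ be the number of edges within distance $L$ of $e_0$, and define
$$
m(p)=\phi^1_p[\omega_{e_0}],\qquad t_L(p)=\sum_{f:\ \operatorname{dist}(e_0,f)>L}\Cov_{\phi^1_p}(\omega_{e_0},\omega_f).
$$
By symmetry, $e_0$ may be replaced by any other edge in these definitions. The function $m$ is increasing, all the covariances are non-negative, and $t_L(p)\to0$ as $L\to\infty$ if $\chi(p)<\infty$. The next lemma is standard (cf. \cite[Proposition 2.1]{Hut}).

\begin{lemma}\label{lem:chi}
We have $\chi(p)<\infty$ for almost every $p\in(0,1)$.
\end{lemma}
\begin{proof}
Let $F$ be finite and $s\geq0$, and define $p_s$ by $h(p_s)=h(p)+s$. The FKG inequality in finite volume, followed by a limit, gives
$$
\phi^1_p\big[\omega_{e_0}e^{s|\omega\cap F|}\big]\big/\phi^1_p\big[e^{s|\omega\cap F|}\big]\leq m(p_s),
$$
with equality at $s=0$. If $m$ is differentiable at $p$, differentiating at $s=0$ and letting $F$ grow yields $\chi(p)\leq p(1-p)m'(p)$. A monotone function is differentiable almost everywhere.
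\end{proof}

\subsection{Good boxes and unique crossings}
Following \cite{Pis}, $\ps$ is the infimum of those $p$ such that, for some $j$, the two-point function of the free measure on $\{0,\dots,j\}\times\{-n,\dots,n\}^{d-1}$ is bounded away from zero, uniformly in $n$ and in the two points.

Let $\Good_k$ be the event that $\omega|_{E_k}$ has a cluster touching all faces of $\Lambda_k$, called the \emph{giant}, and that all its other clusters have diameter less than $k/100$. A translate of $\Lambda_k$ is \emph{good} if the translated event occurs.

\begin{theorem}[{\cite[Theorem 3.1]{Pis}}]\label{thm:Pis}
For $p>\ps$ and $\alpha>1$, there is $c>0$ such that, for all large $k$ and all $\xi$,
$\phi^\xi_{\Lambda_{\alpha k},p}[\Good_k]\geq1-e^{-ck}$.
\end{theorem}

Suppose two good translates of $\Lambda_k$ differ by a shift of length at most $k$ along a coordinate axis. Then their giants intersect, since a crossing of the first box in that direction contains a path of diameter at least $k$ in the second.

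For $r<r'$, let $\UC_{r,r'}$ be the event that at most one cluster of $\omega|_{E_{r'}\setminus E_r}$ meets both $\Lambda_r$ and $\partial\Lambda_{r'}$.

\begin{lemma}\label{lem:UC}
For $p>\ps$, there are $c,C>0$ such that $\mu[\UC_{r,r'}^c]\leq C(r')^de^{-c(r'-r)}$ for all $1\leq r<r'$ and all $\mu\in\MM_p(E_{r'}\setminus E_r)$.
\end{lemma}
\begin{proof}
We may assume that $k=\lfloor(r'-r)/6\rfloor$ is large. For $v\in\partial\Lambda_{r+3k}$, the box $v+\Lambda_{2k}$ lies in the annulus. By Theorem \ref{thm:Pis} and (SMP), all the boxes $v+\Lambda_k$ are good, except with the stated probability. Their giants then belong to a single cluster of the annulus. An open path crossing the annulus visits some $v\in\partial\Lambda_{r+3k}$ and leaves $v+\Lambda_k$, so it belongs to this cluster.
\end{proof}

\subsection{Decision trees and exploration couplings}
A \emph{decision tree} on a finite set $E$ queries the states of distinct edges one at a time. The next edge, and the decision to stop, are functions of the previous answers. We write $K=K(\omega)$ for the set of queried edges. A \emph{randomised} decision tree may also use a random seed independent of $\omega$.

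\begin{theorem}[{\cite{DRT}, \cite[Theorem 2.2]{Hut}}]\label{thm:OSSS}
Let $\mu$ be monotonic and let $f,g:\{0,1\}^E\to\{0,1\}$. Suppose that $f$ is increasing and that $g$ is determined by the answers to a decision tree. Then
$$
|\Cov_\mu(f,g)|\leq\sum_{e\in E}\mu[e\in K]\Cov_\mu(f,\omega_e).
$$
\end{theorem}
It matters below that $g$ need not be monotone.

\begin{coupling}\label{coupling}
Let $\nu,\rho$ be probability measures on $\{0,1\}^E$ and let $(U_k)$ be i.i.d.\ uniform on $[0,1]$. Set $F_0=\emptyset$. At step $k\geq 1$, choose $e_k\notin F_{k-1}$ as a function of the values revealed so far, put $F_k=F_{k-1}\cup\{e_k\}$, and reveal
$$
X_{e_k}=\id\big[U_k\leq\nu[\omega_{e_k}\mid X_{F_{k-1}}]\big],\qquad Y_{e_k}=\id\big[U_k\leq\rho[\omega_{e_k}\mid Y_{F_{k-1}}]\big].
$$
Continue until $E$ is exhausted, and denote the joint law by $\PP$. For any stopping time $\tau$ of the revealed values, the following hold.
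\begin{enumerate}
\item[(i)] $X\sim\nu$ and $Y\sim\rho$. Given the first $\tau$ steps, $X\sim\nu[\,\cdot\mid X_{F_\tau}]$ and $Y\sim\rho[\,\cdot\mid Y_{F_\tau}]$.
\item[(ii)] $(Y,F_\tau)$ has the law of $(\omega,K)$ for $\omega\sim\rho$ and some randomised decision tree. The same is true of $(X,F_\tau)$, with $\omega\sim\nu$.
\item[(iii)] If $\nu=\mu[\,\cdot\mid\omega_e=1]$ and $\rho=\mu[\,\cdot\mid\omega_e=0]$ with $\mu$ monotonic, then $X\supseteq Y$.
\end{enumerate}
\end{coupling}
\begin{proof}
Start instead from $Y\sim\rho$ and independent uniform variables $(U'_k)$. With $y_k=\rho[\omega_{e_k}\mid Y_{F_{k-1}}]$, put $U_k=y_kU_k'$ if $Y_{e_k}=1$ and $U_k=y_k+(1-y_k)U_k'$ otherwise, and define $X_{e_k}$ from $U_k$ as above. This is a decision tree for $Y$ with seed $(U_k')$, so given the first $k-1$ steps, $Y\sim\rho[\,\cdot\mid Y_{F_{k-1}}]$. Hence $U_k$ is uniform and independent of the past, and we have reconstructed $\PP$. This proves (i) and (ii) for $Y$, and $X$ is symmetric. The tree is told to stop on answers of probability zero. Item (iii) follows by induction on $k$.
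\end{proof}

\subsection{On constants}
The letters $c,C$ denote positive constants whose values may change between occurrences. They may depend on all fixed parameters, but not on the scales $n$ and $N$, on boundary conditions, or on decision trees.

\section{Proofs of Main Theorems}\label{sec:proofs}
\subsection{From a criterion to almost every parameter: Proof of Theorem \ref{thm:main}}\label{sec:main}
For $n,R\in\N$, define
$$
\Delta_n(p)=\phi^1_{\Lambda_n,p}[\omega_{e_0}]-\phi^0_{\Lambda_n,p}[\omega_{e_0}],\qquad\delta_R(p)=\max_\xi\phi^\xi_{\Lambda_{4R},p}[\Good_{2R}^c],\qquad a_R=\frac1{2d(75R)^d}.
$$
Note that $\Delta_n$ decreases with $n$ and that $\delta_R$ is continuous in $p$. Everything rests on the following criterion.

\begin{theorem}\label{thm:criterion}
There is $\delta_*=\delta_*(d)>0$ with the following property. Let $\ps<p_-<p<p_+<1$ and $R,L\in\N$ satisfy $\delta_R(p)<\delta_*$ and
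\begin{equation}\label{eq:gamma}
\gamma:=\max\{t_L(p_-),t_L(p_+)\}+V_L\big(m(p_+)-m(p_-)\big)\leq a_R/4.
\end{equation}
Then $\Delta_n(p)\leq Ce^{-cn}$ for all $n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal U$ be the interior of the set of $p\in(\ps,1)$ for which $\Delta_n(p)$ decays exponentially. Put
$$
Z_{R,L}=\{p\in(\ps,1)\mid\delta_R(p)<\delta_*,\ t_L(p)\leq a_R/8\}.
$$
By Theorem \ref{thm:Pis}, every $p>\ps$ with $\chi(p)<\infty$ lies in some $Z_{R,L}$. A subset of $\mathbb R$ has only countably many points which are isolated from the left or from the right. Discard these points for every $Z_{R,L}$, along with the discontinuities of $m$.

If $p\in Z_{R,L}$ has not been discarded, there are $p_-<p<p_+$ in $Z_{R,L}$ arbitrarily close to $p$. We may thus arrange that $\delta_R<\delta_*$ on $[p_-,p_+]$ and $V_L(m(p_+)-m(p_-))\leq a_R/8$. Theorem \ref{thm:criterion} then applies to every point of $(p_-,p_+)$, so $p\in\mathcal U$. Hence $\chi=\infty$ at all but countably many points of $\mathcal N$, and $\mathcal N$ is null by Lemma \ref{lem:chi}.

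It remains to prove \eqref{RWM} for $p\in\mathcal U$. Let $F\subseteq E$, and suppose that each edge of $F$ has an endpoint $v$ with $v+E_j\subseteq E$. By (SMP) and (CBC), an increasing coupling of $\phi^\xi_{E,p}$ and $\phi^1_{E,p}$ disagrees at a given edge of $F$ with probability at most $\Delta_j(p)$. So for all $\xi,\xi'$,
\begin{equation}\label{eq:TV}
d_{TV}\big(\phi^\xi_{E,p}|_F,\phi^{\xi'}_{E,p}|_F\big)\leq2|F|\Delta_j(p).
\end{equation}
In particular, $\phi^0_p=\phi^1_p$. The passage from such a bound to a ratio bound goes back to Alexander \cite{Ale}, and we give a direct argument for boxes.

Let $n$ be large, $r=\lfloor4n/3\rfloor$, $r'=\lfloor5n/3\rfloor$ and $F=E_{r'}\setminus E_r$, and abbreviate $\phi^\xi=\phi^\xi_{\Lambda_{2n},p}$. Let $\omega,\omega'$ be configurations on $E_n$, and let $\zeta\in\UC_{r,r'}$ be a configuration on $F$. Once the clusters of $\zeta$ are contracted, the graphs inside and outside $F$ share at most one vertex. Given $\zeta$, the cluster count is therefore the sum of a function of the inside and a function of the outside and $\xi$. It follows that
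$$
\phi^\xi[\omega,\zeta]\,\phi^{\xi'}[\omega',\zeta]=\phi^\xi[\omega',\zeta]\,\phi^{\xi'}[\omega,\zeta].
$$
Taking square roots and summing over $\zeta\in\UC_{r,r'}$,
$$
\sqrt{\phi^\xi[\omega]\phi^{\xi'}[\omega']}\sum_\zeta\sqrt{\phi^\xi[\zeta\mid\omega]\phi^{\xi'}[\zeta\mid\omega']}=\sqrt{\phi^\xi[\omega']\phi^{\xi'}[\omega]}\sum_\zeta\sqrt{\phi^\xi[\zeta\mid\omega']\phi^{\xi'}[\zeta\mid\omega]}.
$$
Both sums are at most $1$. Both are at least $1-Ce^{-cn}$, by $\sqrt{ab}\geq\min\{a,b\}$, Lemma \ref{lem:UC}, and \eqref{eq:TV} with $E=E_{2n}\setminus E_n$ and $j=\lfloor n/4\rfloor$. Squaring and summing over $\omega'$ gives $\phi^\xi[\omega]\leq(1+Ce^{-cn})\phi^{\xi'}[\omega]$ for all $\xi,\xi'$. As the marginal of $\phi_p$ on $E_{2n}$ is a mixture of the $\phi^\xi$, this is \eqref{RWM}.
\end{proof}

\subsection{Consequences for the Potts model: Proof of Theorem \ref{thm:Potts}}
\begin{proof}[Proof of Theorem \ref{thm:Potts}]
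Let $p=1-e^{-\beta}$. In the Edwards--Sokal coupling, $\pi_\beta$ is obtained from $\omega\sim\phi_p$ by giving colour $1$ to infinite clusters and independent uniform colours to finite ones. Let
$$
\mathcal H=\UC_{n,2n}\cap\UC_{4n,8n}\cap\{\Lambda_n\cc\infty\}.
$$
If $\Good_k$ occurs for all $k\geq n$, the giants are nested and $\Lambda_n\cc\infty$. So $\phi_p[\mathcal H^c]\leq Ce^{-cn}$ by Theorem \ref{thm:Pis} and Lemma \ref{lem:UC}.

On $\mathcal H$, no finite cluster crosses either annulus, so $A$ and $B$ are independent given $\omega$. The conditional probability of $A$ then equals a function $f(\omega|_{E_{2n}})$, computed by giving colour $1$ to the clusters which reach $\partial\Lambda_{2n}$. Likewise, that of $B$ equals a function $g$ of the edges outside $E_{4n}$, computed by giving colour $1$ to the clusters which are infinite or reach $\Lambda_{4n}$. Hence
$$
|\pi_\beta[A\cap B]-\pi_\beta[A]\pi_\beta[B]|\leq|\Cov_{\phi_p}(f,g)|+3\phi_p[\mathcal H^c]\leq Ce^{-cn}
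$$
by \eqref{RWM}.

For analyticity, we use a result of D'Alimonte and Gassmann \cite[Theorems 1.2 and 1.4]{DG}, which builds on work of Ott \cite{Ott}. It states that expectations of local functions and $\theta(p)=\phi^1_p[0\cc\infty]$ are analytic near $p$, under two hypotheses. The first is that, for every $\alpha>1$, the marginals of $\phi^0_{\Lambda_{\alpha n},p}$ and $\phi^1_{\Lambda_{\alpha n},p}$ on $\Lambda_n$ are exponentially close in total variation, which is \eqref{eq:TV}. The second is the conclusion of Theorem \ref{thm:Pis}. Finally, the magnetisation is a constant multiple of $\theta$, and the derivative of the free energy with respect to $h(p)$ is a constant multiple of $m$.
\end{proof}

\subsection{Absorbing a conditioning into a change of parameter}
We turn to the proof of Theorem \ref{thm:criterion}. Our first goal is to show that, in Coupling \ref{coupling}, a configuration at a lower parameter is almost contained in one at a higher parameter. This will hold even if they have different boundary conditions and are conditioned on rare events.

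\begin{lemma}\label{lem:martingale}
In Coupling \ref{coupling}, for any strictly positive probability measures $\mu^\vee,\mu^\wedge$ on $\{0,1\}^E$,
$$
M_k=\left(\frac{\mu^\vee[(X\vee Y)_{F_k}]\;\mu^\wedge[(X\wedge Y)_{F_k}]}{\nu[X_{F_k}]\;\rho[Y_{F_k}]}\right)^{1/2}
$$
is a supermartingale with $M_0=1$.
\end{lemma}
\begin{proof}
Condition on the first $k-1$ steps. Let $u\leq v$ be the two thresholds with which $U_k$ is compared, in increasing order. Then $e_k$ is open in $X\vee Y$ exactly when $U_k\leq v$, and in $X\wedge Y$ exactly when $U_k\leq u$. Put $a=\mu^\vee[\omega_{e_k}\mid(X\vee Y)_{F_{k-1}}]$, $b=\mu^\wedge[\omega_{e_k}\mid(X\wedge Y)_{F_{k-1}}]$ and
$$
\Xi(w,t)=\begin{cases}w/t&\text{if }U_k\leq t,\\(1-w)/(1-t)&\text{if }U_k>t.\end{cases}
$$
Whichever of $X$ and $Y$ has the larger threshold, $(M_k/M_{k-1})^2=\Xi(a,v)\,\Xi(b,u)$. Each factor has mean at most $1$, and the Cauchy--Schwarz inequality finishes the proof.
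\end{proof}

The next lemma is a strict form of the FKG lattice condition, with an error confined to the boundary.

\begin{lemma}\label{lem:lattice}
Let $p'<p''$, $\varepsilon=h(p'')-h(p')$, $\mu'\in\MM_{p'}(E_{r'})$ and $\mu''\in\MM_{p''}(E_{r'})$. For configurations $X,Y$ on $E_{r'}$ with $Y\in\UC_{r,r'}$, and $D=X\setminus Y$,
$$
\frac{\mu''[X\vee Y]\,\mu'[X\wedge Y]}{\mu'[X]\,\mu''[Y]}\geq e^{\varepsilon|D|}\,q^{-2|D\setminus E_r|}.
$$
\end{lemma}
\begin{proof}
By \eqref{eq:kappa} and the supermodularity of $\kappa^1$,
\begin{align*}
\frac{\mu''[X\vee Y]}{\mu''[Y]}&\geq e^{h(p'')|D|}q^{\kappa^0(X\vee Y)-\kappa^0(Y)},\\
\frac{\mu'[X]}{\mu'[X\wedge Y]}&\leq e^{h(p')|D|}q^{\kappa^1(X)-\kappa^1(X\wedge Y)}\leq e^{h(p')|D|}q^{\kappa^1(X\vee Y)-\kappa^1(Y)}.
\end{align*}
Let $\mathfrak b=\kappa^0-\kappa^1+1$ be the number of clusters touching $\partial\Lambda_{r'}$. It suffices to show that $\mathfrak b(Y)-\mathfrak b(Y\cup D)\leq2|D\setminus E_r|$.

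Since $Y\in\UC_{r,r'}$, we can choose a boundary cluster $\mathcal C$ of $Y$ such that all other boundary clusters avoid $\Lambda_r$. At most $2|D\setminus E_r|$ of these others contain an endpoint of an edge of $D$. The remaining ones are still boundary clusters of $Y\cup D$, distinct from the one containing $\mathcal C$.
\end{proof}

Let $j=\lfloor\sqrt n\rfloor$ and $r_i=n+ij$ for $0\leq i\leq j$. Let $\Sh_n$ be the event that $\UC_{r_{i-1},r_i}$ occurs for at least $j/2$ of the indices $1\leq i\leq j$. These shells are edge-disjoint subsets of $E_{2n}$. By (SMP) and Lemma \ref{lem:UC}, for $p>\ps$, $\mu\in\MM_p(E_{2n})$ and $n$ large,
\begin{equation}\label{eq:shells}
\mu[\Sh_n^c]\leq2^j\big(Cn^de^{-cj}\big)^{j/2}\leq e^{-c'n}.
\end{equation}

\begin{proposition}\label{prop:absorb}
Let $p'<p''$, $\varepsilon=h(p'')-h(p')$, $\mu'\in\MM_{p'}(E_{2n})$ and $\mu''\in\MM_{p''}(E_{2n})$, and let $B',B''$ be non-empty events. Apply Coupling \ref{coupling} to $\nu=\mu'[\,\cdot\mid B']$ and $\rho=\mu''[\,\cdot\mid B'']$, with any rule which first exhausts $E_n$, then $E_{n+1}$, and so on. For $n\geq n_0(\varepsilon,q,d)$,
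$$
\PP\Big[Y\in\Sh_n,\ |(X\setminus Y)\cap E_n|>\frac{2H}{\varepsilon}\Big]\leq\frac1n,\qquad\text{where }H=\log\frac{n^2}{\mu'[B']\mu''[B'']}.
$$
\end{proposition}
\begin{proof}
Take $\mu^\vee=\mu''$ and $\mu^\wedge=\mu'$ in Lemma \ref{lem:martingale}. By the maximal inequality, $\max_kM_k\leq n$ with probability at least $1-1/n$. Suppose that this occurs and that $Y\in\Sh_n$, and let $D_i=|(X\setminus Y)\cap E_{r_i}|$.

At step $k=|E_{r_i}|$, we have $F_k=E_{r_i}$. Since $\nu\leq\mu'/\mu'[B']$ and $\rho\leq\mu''/\mu''[B'']$, Lemma \ref{lem:lattice}, applied to the marginals on $E_{r_i}$, gives
$$
\varepsilon D_i-2(\log q)(D_i-D_{i-1})\leq H\qquad\text{whenever }Y\in\UC_{r_{i-1},r_i}.
$$
If $D_0>2H/\varepsilon$, then $D_0\geq1$ and $H<\varepsilon D_i/2$ for all $i$. Using $\log q\leq q$, we get $D_i\geq(1+\frac{\varepsilon}{4q})D_{i-1}$ for at least $j/2$ indices. Hence $|E_{2n}|\geq D_j\geq(1+\frac{\varepsilon}{4q})^{j/2}$, which is false for large $n$.
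\end{proof}

\subsection{Large deviations for decision trees}
For an edge set $K$, let $K^L$ be the set of edges within distance $L$ of $K$, so that $|K^L|\leq V_L|K|$. In this subsection, all decision trees act on $E_{2n}$ and always satisfy $K^L\subseteq E_n$.

Enlarging $K$ to $K^L$ is what makes the next bound small. Whether $e$ belongs to $K^L$ is decided before any edge near $e$ is seen, so only long-range covariances contribute.

\begin{lemma}\label{lem:steer}
For any $p'\in(0,1)$ and any randomised decision tree making at most $N$ queries,
$$
\Big|\phi^1_{p'}\Big[\sum_{e\in K^L}\big(\omega_e-m(p')\big)\Big]\Big|\leq t_L(p')N,
$$
where the expectation includes the seed.
\end{lemma}
\begin{proof}
By conditioning on the seed, we may assume that the tree is deterministic. The expectation equals $\sum_{e\in E_n}\Cov_{\phi^1_{p'}}(\omega_e,\id_{e\in K^L})$. Fix $e$, and halt the tree just before it first queries an edge within distance $L$ of $e$. The answers to the halted tree determine whether $e\in K^L$. By Theorem \ref{thm:OSSS},
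$$
\big|\Cov_{\phi^1_{p'}}(\omega_e,\id_{e\in K^L})\big|\leq\sum_{f:\ \operatorname{dist}(e,f)>L}\phi^1_{p'}[f\in K]\Cov_{\phi^1_{p'}}(\omega_e,\omega_f).
$$
Summing over $e$ gives at most $t_L(p')\sum_f\phi^1_{p'}[f\in K]\leq t_L(p')N$.
\end{proof}

From now on, fix $\ps<p_-<p<p_+<1$ and $L$, define $\gamma$ as in \eqref{eq:gamma}, and set
$$
S(\omega,K)=\sum_{e\in K^L}\big(\omega_e-m(p_-)\big).
$$

\begin{proposition}\label{prop:LD}
For every $s>0$, there is $c>0$ such that the following holds for all large $n$. For every $N\geq1$, every $\mu\in\MM_p(E_{2n})$ and every randomised decision tree making at most $N$ queries,
$$
\mu\big[|S(\omega,K)|\geq(\gamma+s)N\big]\leq2n^2e^{-cN}+e^{-cn}.
$$
\end{proposition}
\begin{proof}
Again, we may assume that the tree is deterministic. By \eqref{eq:shells}, it is enough to show that $\mu[B]\leq n^2e^{-cN}$ when $B$ is non-empty and equal to one of
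$$
B_+=\{S(\omega,K(\omega))\geq(\gamma+s)N\},\qquad B_-=\{S(\omega,K(\omega))\leq-(\gamma+s)N\}\cap\Sh_n.
$$

If $B=B_+$, apply Coupling \ref{coupling} on $E_{2n}$ with $X\sim\mu[\,\cdot\mid B]$ and $Y\sim\phi^1_{p_+}$. First reveal the edges which the tree queries when it is run on $X$, and call this set $K$. Then reveal the rest of $E_n$, then $E_{n+1}$, and so on. By item (ii) of the coupling, $K$ is also the queried set of a randomised decision tree for $Y$. So Lemma \ref{lem:steer} gives
$$
\PP[S(Y,K)]\leq t_L(p_+)N+V_LN\big(m(p_+)-m(p_-)\big)\leq\gamma N,
$$
whereas $S(X,K)\geq(\gamma+s)N$ almost surely.

If $B=B_-$, take $X\sim\phi^1_{p_-}$ and $Y\sim\mu[\,\cdot\mid B]$, and proceed in the same way, running the tree on $Y$. Now Lemma \ref{lem:steer} gives $\PP[S(X,K)]\geq-\gamma N$, whereas $S(Y,K)\leq-(\gamma+s)N$ almost surely.

In both cases,
$$
sN\leq\PP[S(X,K)-S(Y,K)]\leq\PP\big[|(X\setminus Y)\cap K^L|\big].
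$$
The last random variable never exceeds $V_LN$. Moreover, $\PP[Y\notin\Sh_n]\leq1/n$, by \eqref{eq:shells} at $p_+$ in the first case and by the definition of $B_-$ in the second. Let $\varepsilon=\min\{h(p_+)-h(p),h(p)-h(p_-)\}$. Proposition \ref{prop:absorb} yields
$$
sN\leq\frac2\varepsilon\log\frac{n^2}{\mu[B]}+\frac{2V_LN}n.
$$
For $n\geq4V_L/s$, this rearranges to $\mu[B]\leq n^2e^{-\varepsilon sN/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}
Two sites of $\Z^d$ are \emph{$*$-neighbours} if their distance is $1$. Choose $\lambda=\lambda(d)$ such that, for every $k$, at most $\lambda^k$ $*$-connected sets of $k$ sites contain the origin. We take $\delta_*=(4\lambda)^{-2\cdot9^d}$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $n$ be large, abbreviate $\phi^\xi=\phi^\xi_{\Lambda_{2n},p}$, and put $\mu=\frac12(\phi^0+\phi^1)\in\MM_p(E_{2n})$.

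\smallskip
\emph{Step 1: From the boundary to a single edge.} For $F\subseteq E_{2n}$, let
$$
g_F(\omega)=\frac{\phi^1[\omega_F]}{\phi^0[\omega_F]+\phi^1[\omega_F]},\qquad g=g_{E_{2n}},
$$
so that $g_F=\mu[g\mid\omega_F]$. The density of $\phi^1$ with respect to $\phi^0$ is increasing by \eqref{eq:kappa}. Hence so is its conditional expectation $\phi^1[\omega_F]/\phi^0[\omega_F]$, and so is $g_F$. The identity
$$
\mu[\omega_e\mid\omega_F]=g_F\,\phi^1[\omega_e\mid\omega_F]+(1-g_F)\,\phi^0[\omega_e\mid\omega_F]
$$
and (CBC) now show that $\mu$ is monotonic.

Apply Coupling \ref{coupling} with $X\sim\mu[\,\cdot\mid\omega_{e_0}=1]$ and $Y\sim\mu[\,\cdot\mid\omega_{e_0}=0]$, so that $X\supseteq Y$. Let $F\ni e_0$ be the set revealed at some stopping time. Since $\mu[g]=\frac12$ and $\mu[g\omega_{e_0}]=\frac12\phi^1[\omega_{e_0}]$, item (i) of the coupling gives
\begin{equation}\label{eq:Delta}
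\Delta_{2n}(p)=4\Cov_\mu(g,\omega_{e_0})\leq\PP[g(X)-g(Y)]\leq\PP[g_F(X)\neq g_F(Y)].
\end{equation}
Suppose that $F\subseteq E_n$ and that $X|_F$ and $Y|_F$ connect the same pairs of vertices of $\partial F$. Then $\kappa^\xi(X|_F\cup\zeta)-\kappa^\xi(Y|_F\cup\zeta)$ depends neither on $\xi$ nor on the configuration $\zeta$ outside $F$. So $\phi^\xi[X_F]/\phi^\xi[Y_F]$ does not depend on $\xi$, which means that $g_F(X)=g_F(Y)$.

\smallskip
\emph{Step 2: The exploration.} For $x\in\Z^d$, let $Q_x$ be the edge set of the box $Rx+\Lambda_{2R}$. To \emph{examine} $x$ is to reveal all edges of $Q_x$ not yet revealed. An examined site $x$ is \emph{quiet} if $X=Y$ on $Q_x$ and its box is good for $Y$. Otherwise, it is \emph{active}.

Examine the origin, which is active because $e_0\in Q_0$. Then examine, one at a time, the unexamined $*$-neighbours of active sites. Let $k=\lfloor n/(4R)\rfloor$. Stop when $k$ active sites have been found, in which case the exploration \emph{survives}, or earlier if nothing is left to examine. Let $K$ be the set of edges revealed so far. At most $3^dk$ sites are examined, all of them in $\Lambda_k$. Therefore $K^L\subseteq E_n$ and
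$$
|K|\leq N:=d(15R)^dk.
$$

\smallskip
\emph{Step 3: An exploration which dies is sealed off.} Suppose that the exploration does not survive, and let $\mathcal C$ be the $*$-connected set of active sites. Let $\overline{\mathcal C}$ be its union with the finite nearest-neighbour components of its complement. Let $\Gamma$ be the set of sites outside $\overline{\mathcal C}$ with a $*$-neighbour in $\mathcal C$. Every site of $\Gamma$ is quiet, and every nearest-neighbour path from $\overline{\mathcal C}$ to its complement meets $\Gamma$. Moreover, the exterior boundary $\Gamma$ of a finite $*$-connected set is nearest-neighbour connected (\cite[Lemma 2.23]{Kes}, see also \cite{Tim}). Continue by revealing the rest of
$$
F=\bigcup_{x\in\overline{\mathcal C}\cup\Gamma}Q_x,\qquad K\subseteq F\subseteq E_n.
$$
The giants of the boxes indexed by $\Gamma$ all lie in one cluster $\mathcal G$ of $Y|_F$.

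We claim that $X|_F$ and $Y|_F$ connect the same pairs in $\partial F$. Consider an $X$-open path in $F$ between $u,u'\in\partial F$ which is not $Y$-open. Let $f$ be its first $Y$-closed edge, reached at the vertex $w$. For a vertex $v$, let $[v]$ be the site $x$ with $v\in Rx+[0,R)^d$. All edges at $v$ belong to $Q_{[v]}$, and hence $[u]\notin\overline{\mathcal C}$.

The sites $x$ with $f\in Q_x$ form a rectangle containing $[w]$. This rectangle meets $\overline{\mathcal C}\cup\Gamma$ because $f\in F$, and it avoids $\Gamma$ because $X_f\neq Y_f$. So it is contained in $\overline{\mathcal C}$, and $[w]\in\overline{\mathcal C}$. Consequently, the $Y$-open segment from $u$ to $w$ has a vertex $v$ with $x=[v]\in\Gamma$. As $f\notin Q_x$, this segment joins $v$ to the boundary of $Rx+\Lambda_{2R}$, which is at distance more than $R$. So $v$ lies in the giant of that box, and $u\in\mathcal G$. Reversing the path gives $u'\in\mathcal G$, which proves the claim.

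Taking $F=K$ in case of survival, we conclude from \eqref{eq:Delta} that
$$
\Delta_{2n}(p)\leq\PP[\text{the exploration survives}].
$$

\smallskip
\emph{Step 4: Survival is a large deviation.} Complete the coupling on $E_{2n}$ in any order. Both $\mu[\omega_{e_0}=0]$ and $\mu[\omega_{e_0}=1]$ are bounded below in terms of $p$ and $q$, so the laws of $X$ and $Y$ are at most $C\mu$. On survival, one of two things happens.

The first possibility is that at least $k/2$ of the $k$ active sites have boxes which are not good for $Y$. Among any $k/2$ sites, at least $k/(2\cdot9^d)$ are congruent modulo $9$, and for these the boxes $Rx+\Lambda_{4R}$ are disjoint. By (SMP) and a union bound over $*$-connected sets and their subsets, this possibility has probability at most
$$
C(2\lambda)^k\delta_*^{k/(2\cdot9^d)}=C2^{-k}.
$$

The second possibility is that at least $k/2$ active sites have a disagreement in their box. Each edge belongs to at most $5^d$ of the sets $Q_x$, and $X\supseteq Y$ everywhere. Therefore
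$$
S(X,K)-S(Y,K)\geq|(X\setminus Y)\cap K|\geq\frac k{2\cdot5^d}=a_RN,
$$
and one of $|S(X,K)|$ and $|S(Y,K)|$ is at least $a_RN/2\geq(\gamma+a_R/4)N$. By item (ii) of the coupling, $K$ is the queried set of a randomised decision tree for $X$, and of another for $Y$. Proposition \ref{prop:LD} with $s=a_R/4$ bounds the probability of this possibility by $C(n^2e^{-cN}+e^{-cn})$.

Since $k$ and $N$ are of order $n$, we obtain $\Delta_{2n}(p)\leq Ce^{-cn}$.
\end{proof}

\section{Adaptation of the results to attractive lattice gases}\label{sec:gas}
Finite range does for a lattice gas what unique crossings did above, so the proof only gets shorter.

\begin{proof}[Proof of Theorem \ref{thm:gas}]
Choose $R\in\N$ such that $\Phi_W=0$ whenever $W$ has diameter at least $R$. Replace edges by sites, $e_0$ by the origin, $E_n$ by $\Lambda_n$, and $h(p)$ by $h$. Boundary conditions are now configurations, with $0$ and $1$ the empty and the full one. Replace $\Good$, $\UC$ and $\Sh_n$ by the sure event.

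The properties (SMP), (CBC) and monotonicity hold, the maximal Gibbs measure is translation invariant, and the density of the finite volume measure with boundary condition $1$ relative to that with boundary condition $0$ is increasing. Beyond these properties, the form of the random-cluster weights was used in three places.

First, Lemma \ref{lem:lattice} holds for $r'-r\geq R$ with lower bound $\exp(\varepsilon|D|-C|D\setminus\Lambda_r|)$, where $C=C(\Phi)$. Indeed, if $\mu'$ and $\mu''$ have the same boundary condition, the FKG lattice condition gives the bound $e^{\varepsilon|D|}$. The change in weight caused by occupying $D$ depends on the boundary condition only through those $\Phi_W$ for which $W$ meets both $D$ and $\Lambda_{r'}^c$. There are at most $C|D\setminus\Lambda_r|$ such terms. The value of $C$ only affects $n_0$ in Proposition \ref{prop:absorb}.

Second, in Step 3 of Section \ref{sec:criterion}, we may take $F=K$. If the exploration dies, every disagreement in $K$ lies in the box of an active site, all of whose $*$-neighbours were examined. So no interaction term involves both such a disagreement and a site outside $K$, and $g_K(X)=g_K(Y)$.

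Third, the factorisation across an annulus in Section \ref{sec:main} is now the Markov property.

The rest of the proofs of Theorems \ref{thm:criterion} and \ref{thm:main} is unchanged.
\end{proof}

\section{Consequences for the $q$-flow Model and Lattice Gauge Theories}\label{sec:flow}
Let $q\in\N_{\geq2}$ and $x=\frac p{p+q(1-p)}$. A flow $\eta$ is an antisymmetric $\Z/q\Z$-valued function on oriented edges. For sources $A\in(\Z/q\Z)^{\partial\Lambda_n}$ summing to zero, the $q$-flow model $\ell^A_{\Lambda_n,x}$ gives weight $x^{|\operatorname{supp}\eta|}$ to each flow on $\Lambda_n$ with divergence $A$. Its Gibbs measures are the measures on divergence-free flows on $\Z^d$ with conditional laws of this form. Hansen and Klausen showed that, above the slab threshold, the Gibbs measure is unique exactly when $\phi^0_p=\phi^1_p$ \cite[Theorem 5.6]{HK}. With Theorem \ref{thm:main} as input, their argument for $q=2$ gives an exponential rate for every $q$.

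\begin{theorem}\label{thm:flow}
For $p\in\mathcal U$, the Gibbs measure $\ell_x$ of the $q$-flow model satisfies
$$
\big|\ell^A_{\Lambda_{8n},x}[B]-\ell_x[B]\big|\leq Ce^{-cn}
$$
for all $n$, all boundary sources $A$ and all $B\in\mathcal A_{\Lambda_n}$.
\end{theorem}
\begin{proof}
We use two results of \cite{HK}. Let $\mathcal F_A$ be the increasing event that $\omega$ supports a flow with divergence $A$. By \cite[Coupling 5.4]{HK}, one samples $\ell^A_{\Lambda_{8n},x}$ by drawing $\omega\sim\phi^0_{\Lambda_{8n},p}[\,\cdot\mid\mathcal F_A]$ and choosing such a flow uniformly. By \cite[Theorem 3.1]{HK}, $\UC_{4n,8n}$ has probability at least $1-e^{-cn}$ conditionally on any increasing event. As noted in \cite[Section 5]{HK}, this holds for all $q\geq1$ and $p>\ps$, the proof needing only uniform connectivity in thick slabs.

On $\UC_{4n,8n}$, the event $\mathcal F_A$ does not depend on the edges of $E_{4n}$. So the law of $\omega|_{E_{4n}}$ is within $e^{-cn}$ of an element of $\MM_p(E_{4n})$. By \eqref{RWM}, the law of $\omega|_{E_{2n}}$ is within $Ce^{-cn}$ of the marginal of $\phi_p$.

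Suppose that $\omega\in\UC_{n,2n}$, and let $\eta$ be a flow on $\omega$ with divergence $A$. The divergence of $\eta|_{E_n}$ sums to zero over each non-crossing cluster of $\omega|_{E_{2n}\setminus E_n}$, hence also over the crossing one, if there is one. Thus $\eta|_{E_n}$ belongs to the group $G$ of restrictions to $E_n$ of divergence-free flows on $\omega|_{E_{2n}}$. Its conditional law given $\omega$ is $G$-invariant, so it is uniform on $G$. This law depends only on $\omega|_{E_{2n}}$.

By Lemma \ref{lem:UC}, $\ell^A_{\Lambda_{8n},x}[B]$ is therefore within $Ce^{-cn}$ of a number which does not depend on $A$. Finally, $\ell_x[B]$ is an average of these probabilities.
\end{proof}

Under the duality recalled in \cite[Section 6]{HK}, the flow becomes the gradient field of the Potts lattice gauge theory with interactions on $(d-1)$-cells. Theorem \ref{thm:flow} thus gives exponential decay of correlations for local functions of that field. For $d=3$, this is a mass gap for $\Z/q\Z$ Potts lattice gauge theory, for an open set of full measure of the confining couplings dual to $p>\ps$.

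\end{document}
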